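\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[hmargin=3cm,vmargin=3cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}_k}
\newcommand{\I}{\mathcal{I}}
\newcommand{\G}{\mathcal{G}}
\DeclareMathOperator{\spec}{spec}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title{Anderson localization for codings of torus rotations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{Schr\"odinger operators, Anderson localization, torus rotations, Gordon lemma, symbolic dynamics}
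\subjclass[2020]{Primary: 47B36, Secondary: 37B10, 37A30}

\begin{abstract}
We study Schr\"odinger operators on $\ell^2(\Z)$ whose potentials code a rotation of $\T^d$, $d\ge2$, by a finite grid of boxes. Examples are the sum and the product of two codings of circle rotations. For almost every rotation vector, every nonzero coupling, and all but a proportion $k^{-2}$ of the codings with a large number $k$ of intervals in each coordinate, we prove that every point of the coding subshift gives an operator with pure point spectrum and uniformly exponentially localized eigenfunctions. The spectrum has dimension zero, and the Lyapunov exponent is positive on it.

The second frequency is necessary. For every irrational circle rotation and almost every partition into finitely many intervals, almost every coding has a shift with $3$-block Gordon structure, and hence no eigenvalues. This answers a question of Hetzel and Pavlov.
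\end{abstract}

\maketitle

\section{Introduction}

The standard model of a one-dimensional quasicrystal is the operator
\[
(H_Vu)(n)=u(n+1)+u(n-1)+V(n)u(n)
\]
on $\ell^2(\Z)$, where $V$ records which piece of a finite partition is visited by an orbit of a rotation. Such potentials are thought of as too irregular to conduct and too regular to localize. The first half of this heuristic is a theorem of Kotani \cite{kotani}: aperiodic ergodic potentials with finitely many values have no absolutely continuous spectrum. The second half is the problem of absence of eigenvalues.

For circle rotations there is much evidence for the second half. Sturmian potentials never have eigenvalues \cite{DKL}. For codings by two arbitrary intervals, Delyon and Petritis \cite{DP} and Kaminaga \cite{kaminaga} proved almost-sure absence of eigenvalues for almost every frequency. Hetzel and Pavlov \cite{HP} recently extended this to all but countably many pairs of a frequency and an interval length, and asked what happens for typical partitions with more intervals. There is a similar result for typical interval exchanges \cite{CGO}. Moreover, under Boshernitzan's condition the Lyapunov exponent vanishes on the spectrum \cite{DL}, which excludes exponential localization.

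Less is known about rotations of higher-dimensional tori. Chaika, Damanik, Fillman and Gohlke \cite{CDFG} showed that almost every rotation of $\T^2$ has a specially adapted coding which satisfies Boshernitzan's condition. Their method does not reach codings by boxes, whose complexity is superlinear. Sums and products of a low-complexity sequence and a periodic one are treated in \cite{DFG}.

Our main result is that the heuristic fails for typical codings by boxes as soon as there are two frequencies. Let $\chi_1,\dots,\chi_d$ be indicator functions of unions of $k$ intervals of $\T$. We call $\omega=(\chi_1,\dots,\chi_d)$ a \textbf{$k$-coloring}. Given $\alpha\in\T^d$ and $g:\{0,1\}^d\to\R$, put
\begin{equation}\label{pot}
V_x(n)=g\big(\chi_1(x_1+n\alpha_1),\dots,\chi_d(x_d+n\alpha_d)\big),\qquad x\in\T^d,
\end{equation}
and let $X^{(\omega,\alpha)}$ be the closure of $\{V_x\}$. This is a minimal, uniquely ergodic subshift with at most $(2kn)^d$ words of length $n$. Let $\PP$ be the law of a $k$-coloring with independent uniform endpoints (Definition~\ref{coloring}). Let $\gamma_*>0$ be the minimum of the Lyapunov exponent of the Anderson model obtained by applying $g$ to independent fair bits. The theorem uses an explicit Diophantine condition, \emph{admissibility} (Definition~\ref{adm}). It holds for almost every $\alpha$, and for every algebraic $\alpha$ such that $1,\alpha_1,\dots,\alpha_d$ are rationally independent.

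\begin{theorem}\label{main}
Let $d\ge2$, let $\alpha\in\T^d$ be admissible, let $g$ depend on each of its first two variables, and let $0<\gamma<\gamma_*$. For every sufficiently large $k$ there are a constant $C_k$ and a set of $k$-colorings of probability at least $1-k^{-2}$ on which the following holds.

For \emph{every} $V\in X^{(\omega,\alpha)}$, the operator $H_V$ has pure point spectrum, and each eigenfunction $\psi$ has a center $z\in\Z$ such that
\begin{equation}\label{ule}
|\psi(n)|\le C_k\,e^{-\gamma|n-z|}\,|\psi(z)|\qquad\text{for all }n\in\Z.
\end{equation}
\end{theorem}

For instance, let $\alpha_1,\alpha_2$ be the golden and silver means, and let $\lambda\ne0$ be arbitrarily small. The theorem applies to the two-valued potential $\lambda\chi_{B_1\times B_2}(x+n\alpha)$ and to the sum
\begin{equation}\label{sum}
\lambda\chi_{B_1}(x_1+n\alpha_1)+\lambda\chi_{B_2}(x_2+n\alpha_2),
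\end{equation}
for most unions $B_1,B_2$ of sufficiently many intervals. There are no exceptional phases and no exceptional energies.

\begin{corollary}\label{cor}
The set of colorings in Theorem~\ref{main} can be chosen so that, for a constant $C_k'$ and all $V\in X^{(\omega,\alpha)}$:
\begin{enumerate}
\item[(a)] $\sup_t|\langle\delta_n,e^{-itH_V}\delta_m\rangle|\le C'_k(1+|n-m|)e^{-\gamma|n-m|}$ for all $n,m$;
\item[(b)] the Lyapunov exponent is at least $\gamma$ everywhere on the spectrum;
\item[(c)] for every $N\ge1$, the spectrum is covered by $C'_kN^{d+1}$ intervals of length $C'_ke^{-\gamma N}$. In particular, its box and Hausdorff dimensions are zero.
\end{enumerate}
\end{corollary}

With one frequency, the same random choice of endpoints gives the opposite answer. The next theorem answers the question about typical partitions in \cite[Section~3]{HP}, and does so for every irrational rotation.

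\begin{theorem}\label{circle}
Let $\alpha\in\T$ be irrational and $k\ge1$. For almost every $\beta\in\T^k$ the following holds. If $f:\T\to\R$ is constant on each of the intervals cut out by $\beta_1,\dots,\beta_k$, then for almost every $x$ the sequence $f(x+n\alpha)$ has a shift with $3$-block Gordon structure. In particular, its Schr\"odinger operator has no eigenvalues.
\end{theorem}

Thus each summand in \eqref{sum} typically has purely singular continuous spectrum, while the sum is localized.

We know of no earlier proof of exponential localization for a potential given by a finite coding of a rotation. Localization is known for analytic sampling functions at large coupling \cite{BG}. Uniform bounds like \eqref{ule} are known for certain limit-periodic potentials \cite{DG}, and for Lipschitz monotone ones where the Lyapunov exponent is positive \cite{JK}. The subshifts constructed in \cite{ADZ} have spectrum of positive measure, and so show that the Lyapunov exponent of a minimal subshift need not vanish on the spectrum. The closest result to ours is that of Chulaevsky \cite{chul}, who proved uniform localization for all phases at large coupling when the sampling function is an infinite Haar series with random coefficients. We follow his plan of excluding parameters so that the spectra of disjoint boxes are separated for all phases at once. Our induction on scales is of the kind introduced in \cite{FS,vDK}.

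The difficulty is to separate the spectra. In \cite{chul} each scale has its own continuously distributed parameters. Here the values of the potential are fixed, and finitely many endpoints must serve at all scales. Moving an endpoint slightly changes $V$ on a sparse set of sites, which play the part of the free sites of Bourgain and Kenig \cite{BK}. We show that the earlier scales determine the size of an eigenfunction, from above and from below, very precisely. As a result, one changed site moves the difference of two eigenvalues by more than all the others together. The second frequency guarantees that the changes near the two eigenfunctions are not copies of each other.

In Theorem~\ref{main} the number of intervals must be large in terms of $\alpha$, $g$ and $\gamma$, and we do not show that the excluded set of colorings has measure zero. This leaves two questions.

\begin{question}
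Does localization hold for almost every $k$-coloring, with $k$ independent of the coupling?
\end{question}

\begin{question}
Does the sum of two Sturmian potentials with typical frequencies have pure point spectrum?
\end{question}

\section{Definitions and preliminaries}

We identify $\T$ with $[0,1)$ and write $\|t\|$ for the distance from $t$ to $\Z$. A \textbf{box} in $\T^d$ is a product of arcs.

\begin{definition}\label{coloring}
Let $\beta_{i,p}\in[0,1)$ and $\sigma_i\in\{0,1\}$, for $1\le i\le d$ and $1\le p\le 2k$, be independent and uniform. Set
\[
\chi_i(t)=\sigma_i+\#\{p:\beta_{i,p}\le t\}\pmod 2.
\]
Almost surely, $\chi_i$ is the indicator function of a union of $k$ half-open arcs with endpoints $\beta_{i,p}$. We write $\PP$ for the underlying probability measure.
\end{definition}

\begin{definition}\label{adm}
A vector $\alpha\in\T^d$, $d\ge2$, is \textbf{admissible} if it has the following two properties.
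\begin{enumerate}
\item[(D1)] For each $\delta>0$ there is $c_\delta>0$ such that $\|q\cdot\alpha\|\ge c_\delta\prod_i\max(1,|q_i|)^{-1-\delta}$ for all $q\in\Z^d\setminus\{0\}$.
\item[(D2)] Only finitely many pairs of positive integers $q,q'$ satisfy
\[
|q-q'|\le q^{1/10},\qquad \|q\alpha_1\|\le q^{-3/5},\qquad \|q'\alpha_2\|\le q^{-3/5}.
\]
\end{enumerate}
\end{definition}

\begin{lemma}
Almost every $\alpha$ is admissible. So is every algebraic $\alpha$ for which $1,\alpha_1,\dots,\alpha_d$ are rationally independent.
\end{lemma}

\begin{proof}
The first claim follows from the Borel--Cantelli lemma; for (D2) the relevant series is $\sum q^{1/10}q^{-6/5}$.

For algebraic $\alpha$, Schmidt \cite{schmidt} proved (D1), and also that $q^{1+\delta}\|q\alpha_1\|\|q\alpha_2\|<1$ has finitely many solutions for each $\delta>0$. The latter settles the case $q=q'$ of (D2). In general, let $p,p'$ be the integers nearest to $q\alpha_1,q'\alpha_2$. The product of the four linear forms $q$, $q-q'$, $q\alpha_1-p$, $q'\alpha_2-p'$ has modulus at most $q^{-1/10}$. By the subspace theorem \cite{schmidtbook}, the solutions lie in finitely many rational hyperplanes. If $a_1q+a_2q'+a_3p+a_4p'=0$ for infinitely many solutions, then dividing by $q$ gives $a_1+a_2+a_3\alpha_1+a_4\alpha_2=0$ in the limit. So this hyperplane is $q=q'$.
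\end{proof}

We use two consequences of (D1), valid for every $\delta>0$. The first is
\begin{equation}\label{sep}
\|q\alpha_i\|\ge c_\delta|q|^{-1-\delta}\qquad(q\in\Z\setminus\{0\}).
\end{equation}
The second is the classical bound which follows from the Erd\H{o}s--Tur\'an--Koksma inequality \cite[Chapter~2]{KN}: uniformly in $x$ and in the box $Q$,
\begin{equation}\label{disc}
\#\{0\le n<N: x+n\alpha\in Q\}=N|Q|+O_\delta(N^{\delta}).
\end{equation}

A \textbf{solution} at energy $E$ is a function $u:\Z\to\R$ with $u(n+1)+u(n-1)+V(n)u(n)=Eu(n)$ for all $n$. The transfer matrix $T(n,m)\in SL_2(\R)$ sends $(u(n+1),u(n))$ to $(u(m+1),u(m))$. For a finite interval $J\subset\Z$, let $H_J$ be the restriction of $H_V$ to $J$ with zero boundary conditions. All our spectra lie in $\I=[-2-\max|g|,2+\max|g|]$. Fix $M\ge1$ so that $\|T(n,m)\|\le e^{M|n-m|}$ for $E\in\I$.

For $a<b$, let $W(a,b)$ be the value at $b$ of the solution with $u(a)=0$ and $u(a+1)=1$. Then $W(a,b)=\det(E-H_{[a+1,b-1]})$, and every solution satisfies
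\begin{equation}\label{three}
u(n)W(a,b)=u(a)W(n,b)+u(b)W(a,n)\qquad(a<n<b).
\end{equation}

By the \textbf{Anderson model} we mean the potential whose values are independent copies of $g(\xi)$, with $\xi$ uniform in $\{0,1\}^d$. Its Lyapunov exponent $\gamma_{\rm A}(E)$ is positive and continuous, and tends to infinity with $|E|$; see \cite{CKM}. So $\gamma_*=\min\gamma_{\rm A}>0$. We need the following large deviation estimate.

\begin{lemma}[\cite{tsay}; see also {\cite[Section~2]{JZ}}]\label{ldt}
For every $\delta>0$ there is $\eta>0$ such that, in the Anderson model, for all large $n$ and all $E\in\I$, the probability that $\big|\log|W(0,n+1)|-n\gamma_{\rm A}(E)\big|\ge\delta n$ is at most $e^{-\eta n}$.
\end{lemma}

On well-separated points, a random coloring resembles a sequence of coin tosses.

\begin{lemma}\label{coins}
Suppose that $t_1,\dots,t_N\in\T$ are at mutual distances at least $\delta$, and that $4k\delta\ge N$. Then $(\chi_i(t_1),\dots,\chi_i(t_N))$ takes each value with probability at most $2\cdot2^{-N}$.
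\end{lemma}

\begin{proof}
For nonempty $S\subset\{1,\dots,N\}$, consider the mean of $(-1)^{\sum_{n\in S}\chi_i(t_n)}$. If $|S|$ is odd, it vanishes because of $\sigma_i$. If $|S|$ is even, it equals
\[
\Big(\int_0^1(-1)^{\#\{n\in S:\,t_n\ge b\}}\,db\Big)^{2k}\le(1-2\delta)^{2k}\le2^{-N},
\]
since the integrand takes each sign on a set of measure at least $\delta$. Now apply Fourier inversion on $\{0,1\}^N$.
\end{proof}

Let $\G$ be the event that
\[
\|\beta_{i,p}-\beta_{i,p'}-n\alpha_i\|\ge k^{-5}(|n|+1)^{-2}\qquad\text{for all } i,\ p\ne p',\ n\in\Z.
\]
Its complement has probability $O(k^{-3})$. On $\G$ we can pass from one phase to all phases at polynomial cost.

\begin{lemma}\label{phases}
There is $C_0$, depending only on $d$, such that the following holds for large $k$. If $N^{1601}\ge k$, $\mathcal W$ is a set of words of length $N$, and $\mathcal A\subset\G$ is an event, then
\[
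\PP\big(\mathcal A\cap\{V_x|_{[1,N]}\in\mathcal W\text{ for some }x\}\big)\le N^{C_0}\sup_x\PP\big(\mathcal A\cap\{V_x|_{[1,N]}\in\mathcal W\}\big).
\]
\end{lemma}

\begin{proof}
By \eqref{sep} and the definition of $\G$, the points $\beta_{i,p}-n\alpha_i$ with $1\le n\le N$ cut the $i$th circle into half-open arcs of length at least $k^{-5}N^{-2}$. The word $V_x|_{[1,N]}$ is constant on each product of such arcs. So a word which occurs for one $x$ occurs for a set of $x$ of measure at least $N^{-C_0}$. Apply Fubini's theorem.
\end{proof}

\section{Proofs}

Fix $\alpha,g,\gamma$ as in Theorem~\ref{main}, and choose $\gamma<\gamma'<\gamma_0<\gamma_*$. The letters $C,c$ denote positive constants which may depend on these data, but not on $k$ or on the scale. We always assume that $k$ is large. Define scales and rates by
\[
L_0=\lfloor k^{1/1600}\rfloor,\qquad L_{j+1}=\lceil L_j^{1.01}\rceil,\qquad \gamma_{j+1}=\gamma_j-L_j^{-1/200}.
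\]
Then $k\le L_0^{1601}$, and $\gamma_j>\gamma'$ for all $j$. Let $j_*$ be the first index with $L_{j_*}\ge L_0^{250}$. We also fix
\[
C_1=4000d,\qquad \theta=\frac1{3C_1},\qquad \kappa=\frac{\theta}{20},\qquad \epsilon=\frac{\kappa}{10}.
\]

\begin{definition}
A \textbf{test function} at energy $E$ is either a solution, or the product of a solution vanishing at some site $a$ with the indicator function of $(a,\infty)$ or of $(-\infty,a)$. A site $n$ is \textbf{$j$-regular} at $E$ if every test function satisfies
\[
|u(n)|\le e^{-\gamma_jL_j}\max_{|m-n|\le L_j}|u(m)|.
\]
Otherwise $n$ is \textbf{$j$-singular}.
\end{definition}

Regularity depends only on $E$ and on the restriction of $V$ to $[n-L_j,n+L_j]$. From a $j$-regular site we can take a \textbf{step}: a move of length at most $L_j$ which multiplies $|u|$ by at least $e^{\gamma_jL_j}$. The truncated test functions will control both the ends of finite intervals and the near-zeros of eigenfunctions.

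To measure rates of decay we use the local quantity
\[
F_\ell(n)=\log\|T(n,n+\ell+1)\|-\log\|T(n+1,n+\ell+1)\|.
\]
It depends on $E$ and on $V(n+1),\dots,V(n+\ell+1)$, and $|F_\ell|\le M$. For large $\ell$ it is Lipschitz in $E\in\I$ with constant $e^{2M\ell}$. Let $\Gamma_\ell(E)$ be the average of $F_\ell(0)$ over $x\in\T^d$.

We will establish the following properties of a coloring. Each is required for all $x\in\T^d$ and, where relevant, all $E\in\I$.
\begin{enumerate}
\item[$(R_j)$] No two $j$-singular sites are at a distance in $(5L_j,L_j^{4/3}]$.
\item[$(S_j)$] If $J,J'$ are intervals of $20L_j+1$ sites and $L_j\le\dist(J,J')\le L_j^{7/5}$, then
\[
\dist(\spec H_J,\spec H_{J'})>\exp(-L_j^{0.95}).
\]
\item[$(U)$] The average of $F_{L_1}(n)$ over $0\le n<L_1^5$ is within $1/L_1$ of $\Gamma_{L_1}(E)$.
\end{enumerate}

The first scales are inherited from the Anderson model.

\begin{lemma}\label{initial}
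With probability at least $1-Ck^{-3}$, the coloring lies in $\G$ and satisfies $(U)$ and $(R_0),\dots,(R_{j_*})$.
\end{lemma}

\begin{proof}
We first work in the Anderson model. Let $\ell=L_j$. Let $\mathcal E_n$ be the set of $E\in\I$ such that
\[
2|W(a,n)|\ge e^{-\gamma_0\ell}|W(a,n+\ell)|\quad\text{or}\quad 2|W(n,b)|\ge e^{-\gamma_0\ell}|W(n-\ell,b)|
\]
for some $a\in[n-\ell,n)$ or some $b\in(n,n+\ell]$. If $E\notin\mathcal E_n$, then $n$ is $j$-regular. To see this, apply \eqref{three} with endpoints $n\pm\ell$, replacing one of them by the point of truncation if that point lies in the window.

Apply Lemma~\ref{ldt} with a small $\delta$ to the intervals of length at least $\delta\ell$, and use the bound $e^{M\delta\ell}$ on the shorter ones. Outside an event of probability $e^{-c\ell}$, all the ratios $|W(a,n)/W(a,n+\ell)|$ and $|W(n,b)/W(n-\ell,b)|$ are then at most $e^{-(\gamma_{\rm A}(E)-C\delta)\ell}$. So each fixed $E$ lies in $\mathcal E_n$ with probability at most $e^{-c\ell}$.

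The set $\mathcal E_n$ is defined by $2\ell$ polynomial inequalities of degree at most $4\ell$, so it is a union of at most $C\ell^2$ closed intervals. Two such unions meet only if one contains an endpoint of the other. For $|n-n'|>5\ell$ the sets $\mathcal E_n,\mathcal E_{n'}$ are independent, so they meet with probability at most $C\ell^2e^{-c\ell}$.

Now let $\ell=L_1$. Split $[0,\ell^5)$ into residue classes modulo $\ell+1$. In each class the variables $F_\ell(n)$ are independent. By Hoeffding's inequality, for fixed $E$ the average of $F_\ell$ over $[0,\ell^5)$ is within $1/(4\ell)$ of its expectation, except with probability $e^{-c\ell^2}$. Using a net of energies of mesh $e^{-3M\ell}$, we get the bound $1/(2\ell)$ for all $E\in\I$ at once, with a smaller $c$.

Let $N=L_0^{400}$. Let $\mathcal W$ be the set of words of length $N$ which violate this last bound, or which contain a violation of $(R_j)$ for some $j\le j_*$. Since $L_{j_*}^{4/3}\le L_0^{340}$, every such violation fits in a word of length $N$. In the Anderson model, $\mathcal W$ has probability at most $e^{-cL_0}$.

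We have $k\ge N^4$, so by \eqref{sep} Lemma~\ref{coins} applies to the points $x_i+n\alpha_i$, $1\le n\le N$. Hence $\PP(V_x|_{[1,N]}\in\mathcal W)\le2^de^{-cL_0}$ for each $x$. By Lemma~\ref{phases}, with probability at least $1-Ck^{-3}$ the coloring is in $\G$ and no word of $\mathcal W$ occurs for any $x$. This gives $(R_j)$ for $j\le j_*$. Integrating over $x$ shows that $\Gamma_\ell(E)$ is also within $1/(2\ell)$ of the Anderson expectation, and $(U)$ follows.
\end{proof}

The inductive step is deterministic.

\begin{lemma}\label{step}
$(R_j)$ and $(S_j)$ imply $(R_{j+1})$.
\end{lemma}

\begin{proof}
Write $\ell=L_j$, $L=L_{j+1}$ and $\tau=\exp(-\ell^{0.95})$. Suppose that $\dist(E,\spec H_J)>\tau/2$ for every interval $J\subset[n-2L,n+2L]$ of $20\ell+1$ sites. We claim that $n$ is $(j+1)$-regular.

Let $u$ be a test function with $u(n)\neq0$. By $(R_j)$, the set $D$ of $j$-singular sites in $[n-L,n+L]$ has diameter at most $5\ell$. Starting at $n$, try to take $p=\lfloor L/\ell\rfloor-16$ steps of scale $\ell$. If we reach $D$ before finishing, move to a point $z\in D$ at which $|u|$ is largest on $D$.

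Let $v$ be the restriction of $u$ to $[z-10\ell,z+10\ell]$. Let $J$ be this interval, translated by the least amount which places it in the line or half-line on which $u$ is not truncated. Then $v$ is supported in $J$. The vector $(H_J-E)v$ has at most two nonzero entries, each of the form $\pm u(m)$ with $|m-z|\in\{10\ell,10\ell+1\}$. Its norm is at least $\tau|u(z)|/2$. So one such $m$ has $|u(m)|\ge\tau|u(z)|/4$.

Move to $m$, which is not in $D$, and resume taking steps. After one step $|u|$ exceeds $|u(z)|$, so we never return to $D$. The whole path has length at most $p\ell+15\ell+1\le L$, and it multiplies $|u|$ by at least
\[
\tfrac14\tau e^{\gamma_j(L-17\ell)}\ge e^{\gamma_{j+1}L}.
\]
This proves the claim.

Two $(j+1)$-singular sites at a distance in $(5L,L^{4/3}]$ would therefore give intervals $J,J'$ whose spectra are within $\tau$ of each other, with $L\le\dist(J,J')\le L^{4/3}+4L\le\ell^{7/5}$. This contradicts $(S_j)$.
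\end{proof}

It remains to show that $(S_j)$ is very likely once the earlier properties hold. We first extend $(U)$ to all larger scales.

\begin{lemma}\label{avg}
Assume $(U)$. For each integer $r\ge L_1^{10}$ there is an index $\nu\ge1$, independent of the coloring, such that $\ell=L_\nu$ lies in $[r^\theta,r^{1/2}]$ and
\[
\Big|\sum_{n=a}^{a+s-1}F_\ell(n)-s\,\Gamma_\ell(E)\Big|\le Cr^{1-\theta}
\]
for all $x\in\T^d$, $E\in\I$, $a\in\Z$ and $0\le s\le2r$.
\end{lemma}

\begin{proof}
For $\ell\ge L_1$, the torus splits into at most $(2k(\ell+1))^d\le\ell^{1603d}$ boxes on which $x\mapsto F_\ell(0)$ is constant. By \eqref{disc} with $\delta=1/2$, every average of $F_\ell$ over $\ell^{C_1}$ consecutive sites is within $1/\ell$ of $\Gamma_\ell(E)$.

If $r\ge L_1^{2C_1}$, take the largest $\nu$ with $L_\nu^{2C_1}\le r$, and put $N=L_\nu^{C_1}$. Otherwise take $\nu=1$ and $N=L_1^5$, and use $(U)$. In both cases $r^\theta\le\ell\le N\le r^{1/2}$. Cutting the sum into blocks of length $N$ gives an error of at most $2r/\ell+2MN$.
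\end{proof}

The next proposition says that eigenfunctions decay at an almost exact rate. The rate depends on the coloring and the energy, but not on where the eigenfunction is located.

\begin{proposition}\label{profile}
Let $j\ge j_*$, and assume $(U)$ and $(R_0),\dots,(R_j)$. Let $r\in[L_j^{1/20},L_j^{9/10}]$ be an integer, and let $\ell$ be given by Lemma~\ref{avg}. Let $J$ have $20L_j+1$ sites, and suppose that $H_J\psi=E\psi$ and $\max|\psi|=|\psi(z)|=1$. Then $\Gamma=\Gamma_\ell(E)$ lies in $[\gamma/2,M]$. Moreover, for $n\in J$ and $s=|n-z|$:
\begin{enumerate}
\item[(a)] $|\psi(n)|\le\exp\big(-\Gamma\min(s,2r)+r^{1-2\kappa}\big)$;
\item[(b)] $|\psi(n)|\ge\exp\big(-\Gamma s-r^{1-2\kappa}\big)$, provided that $s\le2r$ and that $n$ is at distance at least $r^{0.9}$ from $z$ and from both ends of $J$.
\end{enumerate}
\end{proposition}

\begin{proof}
Note that $r\ge L_1^{10}$. It suffices to treat $n\ge z$. Indeed, reflection preserves the properties $(R_h)$ and the norms of transfer matrices. It replaces $F_\ell(n)$ by $\log\|T(n,n+\ell+1)\|-\log\|T(n,n+\ell)\|$, and by telescoping this changes the sums in Lemma~\ref{avg} by at most $M\ell$.

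Extend $\psi$ by zero. On any window of radius at most $L_j$ it agrees with a test function. In particular $z$ is $h$-singular for all $h\le j$. By $(R_h)$,
\begin{equation}\label{annulus}
m\text{ is $h$-regular whenever }5L_h<|m-z|\le L_h^{4/3}.
\end{equation}
For $n\in J$ put $\Psi(n)=(\psi(n+1),\psi(n))$ and $\rho(n)=|\Psi(n)|>0$. For any $n$ put $\Theta(n)=\max_{m\ge n}|\psi(m)|$. Call $n$ \textbf{$h$-good} if
\[
\Theta(n+L_h)\le e^{-\gamma L_h}\Theta(n).
\]
If $n\in J$ is $h$-good, then $\Theta(n)$ is attained in $J\cap[n,n+L_h)$, and so
\begin{equation}\label{tail}
\Theta(n)\le e^{ML_h}\rho(n).
\end{equation}

\medskip\noindent\textbf{Step 1:} \emph{for $h\le j$, at most $C(rL_h^{-1/4}+r^{4/5})$ sites of $[z+5L_h,z+2r]$ fail to be $h$-good, and none fail if $L_h\ge(4r)^{4/5}$.}

Suppose that $n$ in this range is not $h$-good. Then $\Theta(n+L_h)$ is positive, and is attained at some $m\in J$ with $m\ge n+L_h$. Let $h'$ be the least index $\ge h$ with $L_{h'}^{4/3}\ge m-z$. Then $h'\le j$, and either $h'=h$ or $L_{h'}\le(m-z)^{4/5}$. In both cases $m$ is $h'$-regular by \eqref{annulus}. Let $f\in[h,h']$ be the least index for which $m$ is $f$-regular.

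If $m-L_f\ge n$, then one step from $m$ shows that $n$ is $h$-good. Hence $m-n<L_f$. This forces $f>h$, so $m$ is $(f-1)$-singular and $L_f\le(m-z)^{4/5}$. From $m-z\le2r+(m-z)^{4/5}$ we get $m-z\le4r$. Thus
\[
L_h<L_f\le(4r)^{4/5},
\]
and $n$ is within $L_f$ of an $(f-1)$-singular site in $[z,z+4r]$. By $(R_{f-1})$, at most $C(rL_{f-1}^{-4/3}+1)L_f$ sites $n$ have this last property. Summing over $f$ finishes Step 1.

\medskip\noindent\textbf{Step 2:} \emph{for $n\in J\cap[z,z+2r]$,}
\begin{equation}\label{linear}
|\log\rho(n)+\Gamma(n-z)|\le Cr^{1-\theta/5}.
\end{equation}

Recall that $\ell=L_\nu$. Suppose that $n+1$ is both $(\nu-1)$-good and $\nu$-good, and that $n+\ell+1\in J$. Put $B=T(n+1,n+\ell+1)$ and $v=\Psi(n+1)/\rho(n+1)$. By \eqref{tail},
\[
|Bv|\le\sqrt2\,e^{-\gamma\ell+ML_{\nu-1}}\le e^{-\gamma\ell/2}.
\]
So $B$ is within $e^{-\gamma\ell/2}$ of the rank one map $w\mapsto\langle v^\perp,w\rangle Bv^\perp$, and $|Bv^\perp|\ge1$. The matrix $T=T(n,n+1)$ has determinant one, so $|T^*v^\perp|=|T^{-1}v|=\rho(n)/\rho(n+1)$. Therefore
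\[
F_\ell(n)=\log\frac{\|BT\|}{\|B\|}=\log\frac{\rho(n)}{\rho(n+1)}+O(e^{-\gamma\ell/2}).
\]
Since $L_{\nu-1}\ge r^{0.9\theta}$ and $\ell\le r^{1/2}$, Step 1 shows that this holds for all but $Cr^{1-\theta/5}$ sites of $J\cap[z,z+2r)$. At the other sites, both $F_\ell$ and the increment of $\log\rho$ are bounded by $M$. Now sum, using Lemma~\ref{avg} and $1\le\rho(z)\le\sqrt2$.

\medskip\noindent\textbf{Step 3:} \emph{the upper bound and the size of $\Gamma$.}

Let $h$ be the least index with $L_h\ge(4r)^{4/5}$, so that $L_{h+1}\le r^{0.82}$. By Step 1, every site of $[z+5L_h,z+2r]$ is $h$-good. For $s\le2r$, (a) follows from \eqref{linear}, as $2\kappa=\theta/10$. For $s>2r$ it follows from \eqref{tail} and \eqref{linear} at $z+2r$.

At least one of $z\pm2r$ lies in $J$, say $z+2r$. Iterating the definition of $h$-good gives $\Theta(z+2r)\le e^{-\gamma(2r-6L_h)}$. Comparison with \eqref{linear} shows that $\Gamma\ge\gamma/2$.

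\medskip\noindent\textbf{Step 4:} \emph{the lower bound.}

Let $n$ be as in (b). By \eqref{linear}, it is enough to show that $\rho(n)\le e^{3ML_{h+1}}|\psi(n)|$. We may assume that $\psi(n+1)\ne0$. Let $u$ be the solution with $u(n)=0$ and $u(n+1)=\psi(n+1)$. By \eqref{annulus}, the site $n+1$ is $(h+1)$-regular. Applying this to the truncation of $u$ to $(n,\infty)$, we find $m\in[n+1,n+1+L_{h+1}]\subset J$ with
\[
|u(m)|\ge e^{\gamma L_{h+1}}|\psi(n+1)|.
\]
On the other hand $|u(m)-\psi(m)|\le e^{2ML_{h+1}}|\psi(n)|$, and $|\psi(m)|\le e^{ML_h}\rho(n)$ by \eqref{tail}. Hence
\[
\big(e^{\gamma L_{h+1}}-e^{ML_h}\big)|\psi(n+1)|\le2e^{2ML_{h+1}}|\psi(n)|.
\]
The factor in parentheses exceeds $1$, and the required bound follows.
\end{proof}

Given two distant sites, we now find a coordinate and a scale at which their surroundings are not approximate copies of each other. This is the step that fails for a single frequency.

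\begin{lemma}\label{scale}
Let $L$ be large and let $q$ be an integer in $[L,2L^{7/5}]$. There are $i\in\{1,2\}$ and an integer $r\in[L^{1/20},L^{9/10}]$ such that
\begin{equation}\label{noreturn}
\|(q+m)\alpha_i\|>r^{-1+\epsilon}\qquad\text{for all integers }|m|\le r^{1-\kappa}.
\end{equation}
\end{lemma}

\begin{proof}
Otherwise, for each $i$ and each $r$ in this range, some $m_{i,r}$ violates \eqref{noreturn}. The difference $m=m_{i,r+1}-m_{i,r}$ satisfies $|m|\le3r^{1-\kappa}$ and $\|m\alpha_i\|\le2r^{-1+\epsilon}$. By \eqref{sep} with $\delta=\epsilon$, it is zero. So $q_i=q+m_{i,r}$ does not depend on $r$. The smallest $r$ gives $|q_1-q_2|\le4L^{1/20}$, and the largest gives $\|q_i\alpha_i\|\le L^{-0.89}$. As $L/2\le q_1\le3L^{7/5}$, this contradicts (D2).
\end{proof}

Let $i\in\{1,2\}$. Since $g$ depends on its $i$th variable, there is a choice $\xi\in\{0,1\}^{d-1}$ of the other variables for which changing the $i$th one changes $g$. Given $x$, call a site $n$ \textbf{active} if the bits $\chi_{i'}(x_{i'}+n\alpha_{i'})$, $i'\ne i$, form the pattern $\xi$. This does not depend on $\chi_i$. Write $t_n=x_i+n\alpha_i\in[0,1)$.

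\begin{lemma}\label{active}
Fix $x$, $i\in\{1,2\}$, and a set of $r\ge L_0$ consecutive sites. Let $\mathcal D$ be the event that every arc of length $r^{-1+\epsilon/2}$ contains $t_n$ for some active $n$ in this set. Then $\PP(\G\setminus\mathcal D)\le\exp(-r^{c})$.
\end{lemma}

\begin{proof}
Cut $\T$ into at most $r$ equal arcs $I$, of length between $\frac14r^{-1+\epsilon/2}$ and $\frac13r^{-1+\epsilon/2}$. It suffices to find an active point in each. Put $\delta=\epsilon/(4d)$. If $Q$ is a cube of side $r^{-\delta}$ in the other $d-1$ coordinates, then $r|I\times Q|\ge\frac14r^{\epsilon/4}$. By \eqref{disc}, one of our $r$ orbit points lies in $I\times Q$.

If $r^\delta\ge k^5$, then on $\G$ some such cube carries the pattern $\xi$ throughout, so $\G\subset\mathcal D$. Otherwise let $N=\lfloor r^{\delta/20}\rfloor\le k^{1/4}$, and place $N$ cubes evenly along the diagonal. For each $I$ we get $N$ sites with $t_n\in I$ whose orbit points are $1/(2N)$-separated in every other coordinate. By Lemma~\ref{coins}, the probability that none is active is at most $2^{d-1}(1-2^{1-d})^N$. Now sum over $I$.
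\end{proof}

We can now prove the main estimate. Let $\mathcal A_j$ be the event that the coloring lies in $\G$ and satisfies $(U)$ and $(R_0),\dots,(R_j)$.

\begin{proposition}\label{separation}
For $j\ge j_*$, the probability that $\mathcal A_j$ holds and $(S_j)$ fails is at most $L_j^{-30}$.
\end{proposition}

\begin{proof}
Write $L=L_j$. After shifting $x$, a failure of $(S_j)$ occurs with $J=[1,20L+1]$ and with $J'\subset[1,L^2]$ to its right. Fix $J'$, sites $z\in J$ and $z'\in J'$, and a phase $x$. Let $\mathcal B\subset\mathcal A_j$ be the event that there are eigenfunctions $H_J\psi=E\psi$ and $H_{J'}\phi=E'\phi$ with
\[
\max|\psi|=|\psi(z)|=1,\qquad\max|\phi|=|\phi(z')|=1,\qquad|E-E'|\le\exp(-L^{0.95}).
\]
There are at most $L^4$ choices of $(J',z,z')$. By Lemma~\ref{phases}, it is enough to prove that $\PP(\mathcal B)\le L^{-A}$, where $A=2C_0+34$.

Take $i$ and $r$ from Lemma~\ref{scale} with $q=z'-z$, and put $w=r^{1-\kappa}$. The \textbf{depth} $s(n)$ of a site is $|n-z|$ for $n\in J$ and $|n-z'|$ for $n\in J'$. Let $\mathcal N$ be the set of sites of depth at most $2r$. The interval $J$ contains $r$ consecutive sites of depth at most $r$; let $\mathcal D$ be the event of Lemma~\ref{active} for these sites.

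Let $K$ be a large integer, depending only on $d$, to be chosen at the end. We condition on all parameters except the endpoints $\beta_{i,1},\dots,\beta_{i,2K}$. This determines the active sites, and we assume that $\mathcal D$ holds.

\medskip\noindent\textbf{Step 1:} \emph{choosing endpoints which act at different depths.}

Cut $[0,1)$ into $\lceil r^{1-\epsilon}\rceil$ equal half-open intervals, called \textbf{bins}. We say that $n\in\mathcal N$ belongs to the bin containing $t_n$. By \eqref{sep}, at most $Cr^{2\epsilon}$ sites belong to each bin. A bin is \textbf{defective} if
\begin{itemize}
\item one of its sites is within $r^{0.9}$ of $z$, of $z'$, or of an end of $J$ or $J'$; or
\item two of its sites have depths which differ by at most $w$.
\end{itemize}
There are at most $Cr^{0.9}$ bins of the first kind.

For the second kind, write the two sites as $n=z_1+a$ and $n'=z_2+b$, where $z_1,z_2\in\{z,z'\}$ are the corresponding centers. Then $\|(n-n')\alpha_i\|\le r^{-1+\epsilon}$, and either $|a-b|\le w$ or $|a+b|\le w$. The first alternative is impossible, by \eqref{sep} if $z_1=z_2$ and by \eqref{noreturn} if $z_1\ne z_2$. In the second, $n+n'$ has at most $Cw$ possible values, and by \eqref{sep} $n-n'$ has at most $Cr^{2\epsilon}$. So at most $Cwr^{2\epsilon}$ bins are defective.

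Two bins \textbf{clash} if they are equal, or if they have sites whose depths differ by at most $w$. Each bin clashes with at most $Cwr^{2\epsilon}$ bins.

Reveal the bins of $\beta_{i,1},\dots,\beta_{i,2K}$ in order. Select an endpoint if its bin is not defective and does not clash with the bin of an earlier selected endpoint, and stop selecting once $K$ have been chosen. At each stage the conditional probability of rejection is at most $CKr^{-\kappa+3\epsilon}\le r^{-\kappa/2}$. So $K$ endpoints are selected, except with probability at most $4^Kr^{-\kappa K/2}$.

Assume that they are, and condition on all the bins and on the values of the unselected endpoints. The selected endpoints are then uniform in a product of $K$ bins. The points $t_n$ of the active sites of depth at most $r$ cut each bin into intervals, and hence cut the product into \textbf{cells}. By $\mathcal D$, each cell has conditional probability at most $(2r^{-\epsilon/2})^K$.

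\medskip\noindent\textbf{Step 2:} \emph{at most $|J|^2$ cells meet $\mathcal B$.}

Suppose that $|J|^2+1$ cells do. In each of them choose a coloring in $\mathcal B$, together with its eigenfunctions. The normalized vectors $\psi\otimes\phi$ lie in a space of dimension $|J|^2$, so their Gram matrix is singular. It therefore has an off-diagonal entry of modulus at least $|J|^{-2}$. We obtain colorings $\omega,\tilde\omega$ in different cells whose eigenfunctions satisfy
\begin{equation}\label{overlap}
|J|^{-2}\le|\langle\psi,\tilde\psi\rangle|\le|J|,\qquad|J|^{-2}\le|\langle\phi,\tilde\phi\rangle|\le|J|.
\end{equation}
Here and below, a tilde marks the objects associated with $\tilde\omega$. The eigenvalue equations give
\[
(E-\tilde E)\langle\psi,\tilde\psi\rangle=\sum_{n\in J}(V-\tilde V)(n)\,\psi(n)\tilde\psi(n),
\]
and likewise on $J'$. Subtracting, we get
\begin{equation}\label{small}
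\Big|\sum_{n\in J\cup J'}a_n\Big|=|(E-E')-(\tilde E-\tilde E')|\le2\exp(-L^{0.95}),
\end{equation}
where
\[
a_n=(V-\tilde V)(n)\frac{\psi(n)\tilde\psi(n)}{\langle\psi,\tilde\psi\rangle}\ \text{ on }J,\qquad
a_n=-(V-\tilde V)(n)\frac{\phi(n)\tilde\phi(n)}{\langle\phi,\tilde\phi\rangle}\ \text{ on }J'.
\]

We show that one term dominates this sum. The $i$th bit at $n$ differs for $\omega$ and $\tilde\omega$ exactly when $t_n$ lies between the two positions of a selected endpoint. Since the cells differ, $V\ne\tilde V$ at some active site of depth at most $r$. Let $n_0$ be a site of least depth with $V(n_0)\ne\tilde V(n_0)$, and let $s_0\le r$ be its depth. Its bin is not defective, so Proposition~\ref{profile}(b) applies at $n_0$. Every other site with $V\ne\tilde V$ has depth greater than $s_0+w$. For sites of $\mathcal N$, this is because the selected bins are not defective and do not clash. The remaining sites have depth greater than $2r\ge s_0+w$.

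Apply Proposition~\ref{profile} to all four eigenfunctions. The rates for $\psi$ and $\phi$ differ by at most $e^{2M\ell}|E-E'|\le1/r$, and the same is true for $\tilde\psi$ and $\tilde\phi$. Put $G=\Gamma_\ell(E)+\tilde\Gamma_\ell(\tilde E)\in[\gamma,2M]$. The nonzero values of $|V-\tilde V|$ lie between two positive constants, and $|J|\le21r^{20}$. With \eqref{overlap}, this yields
\[
|a_{n_0}|\ge\exp\big(-Gs_0-3r^{1-2\kappa}\big),\qquad
\sum_{n\ne n_0}|a_n|\le\exp\big(-G(s_0+w)+3r^{1-2\kappa}\big).
\]
Since $w=r^{1-\kappa}$, the second bound is less than half the first. Hence
\[
\Big|\sum a_n\Big|\ge e^{-3Mr}\ge\exp(-3ML^{0.9}),
\]
which contradicts \eqref{small}. This finishes Step 2.

\medskip
Altogether,
\[
\PP(\mathcal B)\le\exp(-r^c)+4^Kr^{-\kappa K/2}+|J|^2(2r^{-\epsilon/2})^K.
\]
Since $r\ge L^{1/20}$, this is at most $L^{-A}$ if we take $K>40(A+3)/\epsilon$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
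By Lemma~\ref{initial}, Lemma~\ref{step} and Proposition~\ref{separation}, $(R_j)$ holds for every $j$, except with probability
\[
Ck^{-3}+\sum_{j\ge j_*}L_j^{-30}\le k^{-2}.
\]
Fix a coloring for which it does. Each $(R_j)$ is a statement about finite words, so it holds for every $V\in X^{(\omega,\alpha)}$.

Let $u$ be a polynomially bounded solution at an energy $E\in\I$, and suppose that $u(z)\ne0$. Then $z$ is $j$-singular for all $j$ from some index $j_1$ on. Let $s=|n-z|\ge L_{j_1}^{6/5}$, and choose $j\ge j_1$ with $L_j^{6/5}\le s<L_{j+1}^{6/5}$. By $(R_j)$, every site $m$ with $5L_j<|m-z|\le2s$ is $j$-regular. So we can take $\lfloor s/L_j\rfloor-6$ steps from $n$, which gives
\begin{equation}\label{decay}
|u(n)|\le e^{-\gamma'(s-7L_j)}\max_{|m-z|\le2s}|u(m)|\le e^{-\gamma s}\max_{|m-z|\le2s}|u(m)|.
\end{equation}
Thus $u$ decays exponentially. The spectral measures of $H_V$ are carried by the energies which admit a nonzero polynomially bounded solution (see \cite{CFKS}). All these energies are eigenvalues, so the spectrum is pure point.

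Finally, let $u$ be an eigenfunction, and choose $z$ to maximize $|u|$. Then we may take $j_1=0$, and \eqref{decay} gives \eqref{ule} with $C_k=\exp(\gamma L_0^{6/5})$.
\end{proof}

\section{Dynamics, Lyapunov exponent and dimension of the spectrum}

The bound \eqref{ule} is the same for all eigenfunctions and all points of the subshift. This makes the consequences listed in the introduction easy to derive.

\begin{proof}[Proof of Corollary~\ref{cor}]
We use the colorings which satisfy every $(R_j)$.

(a) Take an orthonormal basis of eigenfunctions. By Bessel's inequality, those with center $z$ satisfy $\sum|\psi(z)|^2\le1$. So by \eqref{ule},
\[
|\langle\delta_n,e^{-itH_V}\delta_m\rangle|\le\sum_\psi|\psi(n)\psi(m)|\le C_k^2\sum_{z\in\Z}e^{-\gamma(|n-z|+|m-z|)},
\]
and the claim follows.

(b) Fix $E\in\I$. By $(R_j)$, the $j$-singular sites have density at most $CL_j^{-1/3}$ along every orbit. The same number therefore bounds the measure of the set of $x$ for which the origin is $j$-singular. By the Borel--Cantelli lemma, for almost every $x$ the origin is $j$-regular for all large $j$. For such $x$ and $j$,
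\[
\max_{|m|\le L_j}\|T(0,m)\|\ge e^{\gamma L_j}.
\]
For almost every $x$, the quantity $|m|^{-1}\log\|T(0,m)\|$ tends to the Lyapunov exponent as $|m|\to\infty$. So the exponent is at least $\gamma$.

(c) Restrict an eigenfunction with center $z$ to $J=[z-N,z+N]$. By \eqref{ule}, its eigenvalue is within $2C_ke^{-\gamma N}$ of $\spec H_J$. There are at most $(2k(2N+1))^d$ possible matrices $H_J$, each with $2N+1$ eigenvalues. The corresponding closed intervals cover the eigenvalues of $H_V$, and hence their closure, which is the spectrum.
\end{proof}

\section{The one-frequency case}

We finish with codings of a single circle rotation. As in \cite{HP}, a sequence $V$ has \textbf{$3$-block Gordon structure} if there are arbitrarily large $q$ such that
\begin{equation}\label{gordon}
V(n-q)=V(n)=V(n+q)\qquad\text{for }-q<n\le0.
\end{equation}
In that case $H_V$ has no eigenvalues \cite{DP}.

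\begin{proof}[Proof of Theorem~\ref{circle}]
Let $q_j$ be the denominators of the convergents of $\alpha$, let $\epsilon_j=\|q_j\alpha\|$, and put
\[
Z_j=\{n\alpha:0\le n<q_j\}+[-\epsilon_j,\epsilon_j].
\]
If $x$ lies in none of the sets $\beta_p+Z_j$, then $f(x+n\alpha)$ satisfies \eqref{gordon} with $q=q_j$. Let $\Phi_j(\beta)$ be the measure of the set of such $x$. As in \cite{HP}, it is enough to show that $\Phi=\limsup\Phi_j$ is positive. Indeed, a set of $x$ of positive measure then has $3$-block Gordon structure, and almost every orbit meets this set. We prove that $\Phi>0$ almost everywhere by averaging over $\beta$.

First, $b=\limsup(1-|Z_j|)$ is positive. If the partial quotients are unbounded, this follows from $|Z_j|\le2q_j\epsilon_j\le2q_j/q_{j+1}$. Suppose that they are bounded. The points $n\alpha$, $0\le n<q_j$, leave $q_{j-1}$ gaps of length $\epsilon_{j-1}+\epsilon_j$ (see \cite[Section~2]{HP}). Hence
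\[
1-|Z_j|\ge q_{j-1}(\epsilon_{j-1}-\epsilon_j)\ge q_{j-1}\epsilon_{j+1}\ge\frac{q_{j-1}}{2q_{j+2}},
\]
which is bounded away from zero.

By Fubini's theorem $\int\Phi_j\,d\beta=(1-|Z_j|)^k$. So $\int\Phi\,d\beta\ge b^k$ by Fatou's lemma applied to $1-\Phi_j$. Adding $\alpha$ to a single $\beta_p$ changes $\Phi_j$ by at most $|Z_j\triangle(Z_j+\alpha)|\le4\epsilon_j$, which tends to zero. Thus $\Phi$ is invariant under the dense subgroup $(\Z\alpha)^k$ of $\T^k$. It is therefore almost everywhere equal to a constant, which is at least $b^k$.
\end{proof}

The same count shows that Theorem~\ref{main} needs some arithmetic hypothesis. For the potential \eqref{pot}, the set of $x$ at which \eqref{gordon} fails has measure at most $4kd\,q\max_i\|q\alpha_i\|$. So if $\liminf_q q\max_i\|q\alpha_i\|=0$, which is the case for a dense $G_\delta$ set of $\alpha\in\T^d$, then every coloring has almost-sure absence of eigenvalues.

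\end{document}
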